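\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cN}{\mathcal{N}}

\title{On the spectral norm of symmetric random matrices with independent entries on a graph of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A_N$ be the $N\times N$ symmetric matrix obtained by attaching independent random signs to the edges of a deterministic $d$-regular expander with few short cycles, where $d\ge3$ is fixed. We prove that $\|A_N\|=2\sqrt{d-1}+O(N^{-2/3})$ in probability and that the two extreme eigenvalues have independent Tracy--Widom fluctuations. Hence about $69\%$ of all signings satisfy the bound $\|A_N\|\le2\sqrt{d-1}$ conjectured by Bilu and Linial. The assumptions can be propagated along random $2$-lifts. It follows that for every $d\geq 3$ there is an infinite tower of $2$-lifts consisting of non-bipartite Ramanujan graphs, and that such a tower is found by trying random signs.
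\end{abstract}

\section{Introduction}

The study of the spectrum of a symmetric matrix with independent entries began with Wigner \cite{Wig}, and that of its norm with F\"uredi and Koml\'os \cite{FK}. When each row contains many random entries, the norm is now understood down to the scale of its fluctuations. The opposite case, with a bounded number of entries in each row, arises in the construction of expander graphs. There the limit of the norm is not enough: one has to know on which side of its limit the norm lies.

Fix $d\ge3$ and put $q=d-1$. Let $G=G_N$ be a deterministic $d$-regular graph on $N$ vertices. Loops and multiple edges are allowed, and each edge gives two directed edges $e,\bar e$. Attach independent uniform signs $\sigma_e=\sigma_{\bar e}$ to the edges and set
\[
A_N(x,y)=\sum_{e:\,x\to y}\sigma_e .
\]
We denote the eigenvalues of $A_N$ by $\lambda_1\ge\dots\ge\lambda_N$.

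Throughout the paper a \emph{walk} is non-backtracking: it is a sequence of directed edges $e_1,\dots,e_k$ in which $e_{i+1}$ starts at the end of $e_i$ and $e_{i+1}\ne\bar e_i$. It is \emph{closed} if $e_1$ may follow $e_k$ under the same rule. Let $\cN_k(G)$ be the number of closed walks of length $k$. We assume that, for some constants $c>0$ and $0\le\gamma<1/3$,
\begin{itemize}
\item[(G1)] all but one of the eigenvalues of the unsigned adjacency matrix have modulus at most $d-c$;
\item[(G2)] $\cN_k(G)\le N^{\gamma}q^k$ for every $k\ge1$;
\item[(G3)] every connected subgraph with at most $L=(\log N)^c$ edges contains at most one cycle.
\end{itemize}
The Airy$_1$ process is the limit of the points $n^{2/3}(\mu_i-2)$, where $\mu_i$ are the eigenvalues of the $n\times n$ GOE matrix with off-diagonal variance $1/n$. Its largest point has the Tracy--Widom distribution function $F_1$ \cite{TW}. Put
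\[
M=\Big(\frac{d(d-1)}{(d-2)^2}\,N\Big)^{1/3}.
\]
Our main result is the following.

\begin{theo}\label{main}
Assume (G1)--(G3). For every fixed $k$, the vectors
\[
\Big(M^2\Big(\frac{\lambda_i}{\sqrt q}-2\Big)\Big)_{i\le k}
\quad\text{and}\quad
\Big(M^2\Big(-\frac{\lambda_{N+1-i}}{\sqrt q}-2\Big)\Big)_{i\le k}
\]
converge jointly in distribution to two independent copies of the $k$ largest points of the Airy$_1$ process. In particular,
\begin{equation}\label{ram}
\Prob\big(\|A_N\|\le2\sqrt{d-1}\big)\longrightarrow F_1(0)^2\approx0.69 .
\end{equation}
\end{theo}

A signing defines a \emph{$2$-lift} $G'$ of $G$. Its vertices are the pairs $(x,\pm1)$, and an edge $e$ from $x$ to $y$ gives edges from $(x,s)$ to $(y,\sigma_es)$. The spectrum of $G'$ is the union of the spectra of $G$ and $A_N$ \cite{BL}. We call a graph \emph{Ramanujan} if all but one of its eigenvalues lie in $[-2\sqrt q,2\sqrt q]$. Such a graph is connected and non-bipartite. We call a signing \emph{admissible} if $\|A_N\|\le2\sqrt q$. Iterating (\ref{ram}), we obtain

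\begin{theo}\label{tower}
Let $d\ge3$, and let $G^{(0)}$ be uniformly distributed among the simple $d$-regular Ramanujan graphs on $N_0$ vertices, $dN_0$ even. Let $G^{(i+1)}$ be the $2$-lift of $G^{(i)}$ given by a uniformly random admissible signing, if there is one. With probability tending to $1$ as $N_0\to\infty$, the construction never stops, and at every step at least $2/3$ of all signings are admissible.

In particular, for every $d\ge3$ there is an infinite sequence of non-bipartite $d$-regular Ramanujan graphs, each of which is a $2$-lift of the preceding one.
\end{theo}

\begin{remark}\label{examples}
Conditions (G1)--(G3) hold for all but a vanishing proportion of the simple $d$-regular graphs. They also hold for explicit graphs, such as the quotients of the Lubotzky--Phillips--Sarnak graphs carried by the projective line. See Section \ref{secex}.
\end{remark}

\begin{remark}
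Some condition like (G3) is needed. For $d\ge6$, one clique on $d$ vertices creates an eigenvalue at least $d-1>2\sqrt q$ with probability bounded from below. The exponent $1/3$ in (G2) is the point at which short cycles start to contribute to our moment estimates. We do not prove that it is optimal.
\end{remark}

For Wigner matrices with bounded, not necessarily symmetric entries, P\'ech\'e and Soshnikov \cite{PS1,PS2} located the norm within $N^{-6/11+\varepsilon}$ of the edge of the semicircle law. Their lower bound came from a law of large numbers for the traces of high powers. The Tracy--Widom limit, proved by Soshnikov \cite{Sos} for symmetric entries, was later extended to the general case in \cite{TV,EYY,LY}. Feldheim and Sodin \cite{FS} recast the trace method in terms of non-backtracking walks and diagrams, and Sodin applied it to band matrices \cite{Sod2}. The closest predecessor of Theorem \ref{main} is Sodin's paper \cite{Sod1} on the Tracy--Widom law for a regular graph with random signs, in which the graph is random as well. For a deterministic graph, Liu and Zou \cite{LZ} obtained the Tracy--Widom law when $d\ge N^{2/3+\varepsilon}$.

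Bilu and Linial \cite{BL} conjectured that every $d$-regular graph has an admissible signing, and proposed to build Ramanujan graphs by repeated $2$-lifts. Marcus, Spielman and Srivastava \cite{MSS} proved that some signing has $\lambda_1\le2\sqrt q$; see also \cite{HPS}. This controls one end of the spectrum and yields towers of \emph{bipartite} graphs. Mohanty, O'Donnell and Paredes \cite{MOP} showed, under a condition like (G3), that a random signing has norm at most $2\sqrt q+o(1)$. Their error term is no smaller than a negative power of $\log N$. The arithmetic constructions \cite{LPS,Mor} require $q$ to be a prime power. Huang, McKenzie and Yau \cite{HMY} proved that a uniformly random simple $d$-regular graph is Ramanujan with probability tending to about $0.69$. Their theorem provides the first graph $G^{(0)}$ in Theorem \ref{tower} and is used for nothing else. To our knowledge, a Tracy--Widom law for a deterministic graph of bounded degree, and non-bipartite Ramanujan towers of every degree, were not known.

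We count walks of length about $N^{1/3}$ that traverse every edge an even number of times, as in \cite{FS,Sod1}. Two difficulties appear when the graph is fixed and sparse. First, (G1)--(G3) do not exclude dense subgraphs of size a small power of $N$, on which very unlikely signings may dominate the moments. We remove them by stopping a walk once it has created $\log^2N$ cycles, a device related to the selective traces of Friedman \cite{Fri} and the path decomposition of Bordenave \cite{Bor}. Second, a new cycle need not cost a factor $1/N$. We therefore cut the graph of a walk into long paths, which mix, and clusters of short paths, which we estimate separately.

Section 2 collects the estimates on short paths. Theorem \ref{main} is proved in Section 3 and Theorem \ref{tower} in Section 4.

\section{Preliminary estimates}

We take $N$ large and put
\[
\Lambda=s_0=\lceil\log^2N\rceil,\qquad s_1=\lceil\log^8N\rceil,\qquad n_*=\lfloor M\log N\rfloor .
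\]
The positive constants $C,\delta$ may change from line to line. They depend only on $d,c,\gamma$ and on the fixed parameters $p,t_j$ below. The letter $Q$ stands for a quantity of the form $(\log N)^C$.

For a graph $\Gamma$, let $|\Gamma|$ be its number of edges. Its \emph{rank} $\rho(\Gamma)$ is the number of edges, minus the number of vertices, plus the number of components. A \emph{bicycle} is a connected graph of rank two with no vertex of degree one. By (G3), every bicycle in $G$ has more than $L$ edges. An \emph{embedding} is an injective homomorphism.

\begin{lemma}\label{basic}
(a) If $k\ge\Lambda/2$, the number of walks of length $k$ in $G$ with prescribed first and last directed edges is $(1+O(N^{-2}))\,q^{k-1}/(dN)$.

(b) In any graph, the union of three distinct walks with the same length and the same initial and terminal vertices has rank at least two. Thus at most two walks of a given length $k\le L/3$ join two given vertices of $G$.

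(c) Let $h=\lfloor L/10\rfloor$ and $\eta=5hq^{-h}$. A bicycle $\Gamma$ has at most $\eta q^{|\Gamma|}$ embeddings in $G$ that send a given vertex to a given vertex.
\end{lemma}

\begin{proof}
(a) The unsigned non-backtracking matrix of $G$ is unitarily equivalent to a block diagonal matrix with blocks of size at most two \cite[Section 3]{LP}. Constant vectors give the block $q$. The other eigenvalues are $\pm1$ and the roots of $\zeta^2-\lambda\zeta+q$, where $\lambda$ runs over the nontrivial adjacency eigenvalues. By (G1) they have modulus at most $q-\delta$. So the other blocks contribute $O(k(q-\delta)^k)$ to the entries of the $(k-1)$-th power.

(b) Walks from $x$ to $y$ correspond to the lifts of $y$ in the universal cover. For a tree there is one lift. For a connected graph of rank one, the lifts hang at equal depth from equally spaced points of a line. At most two of them lie at a given distance from a fixed lift of $x$.

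(c) We may assume $m=|\Gamma|>L$. There is a trail $v_0,\dots,v_m$ using each edge of $\Gamma$ once, and both of its end vertices are visited more than once. Let $v_i$ be the given vertex. Reversing the trail if necessary, assume $m-i\ge L/2$. The images of $v_0,\dots,v_{m-h}$, together with the edges between them, can be chosen in at most $(d/q)^2q^{m-h}$ ways.

We have $v_m=v_j$ for some $j<m$. If $j\le m-h$, the image of $v_m$ is already known. Otherwise it lies on a cycle of length less than $h$, within distance $h$ of the image of $v_{m-h}$. By (G3) there is at most one such cycle. In both cases there are at most $h$ possible images of $v_m$. By (b) there are at most $2h$ choices for the last $h$ steps.
\end{proof}

The next lemma shows that every cycle beyond the first few has a cost.

\begin{lemma}\label{embed}
Let $\Gamma$ be a subdivision of a connected graph with $k$ edges and rank $\rho$. Its number of embeddings in $G$, multiplied by $q^{-|\Gamma|}$, is at most $C^kN$. If $1\le\rho\le s_1$, then for every fixed $a>0$ it is at most
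\[
C^k\,N^{\gamma}\,(\log N)^{-a\rho}\exp\big(C_a(\log\log N)^2\big).
\]
\end{lemma}

\begin{proof}
A path of length $u$ issued from an already embedded vertex has at most $(d/q)q^u$ images. This gives the first bound. By (G2), a cycle of length $u$ has at most $N^\gamma q^u$ embeddings. Starting from a cycle, we get the bound $C^kN^\gamma$ whenever $\rho\ge1$.

Suppose that $\Gamma$ contains $r\ge1$ vertex-disjoint bicycles. Embed the first one, starting from one of its cycles. Then repeatedly embed a shortest path to a new bicycle, and apply Lemma \ref{basic}(c) to that bicycle. Finally add the remaining paths. This gives the bound $C^kN^\gamma\eta^{r-1}$.

We find disjoint bicycles by the argument of Erd\H os and P\'osa \cite{EP}. We may assume that all degrees are at most $d$. Let $\chi$ be the maximum, over all subgraphs, of the number of edges minus the number of vertices. Initially $\chi=\rho-1$. If $\chi>0$, take a component of rank at least two, delete its leaves repeatedly, and suppress the vertices of degree two. The resulting graph has minimum degree at least three and fewer than $2\rho$ vertices. At least $2^R$ walks of length $R$ start at any vertex, so for some $R=O(\log\rho)$ three of them have the same end. By Lemma \ref{basic}(b) there is a bicycle through only $O(\log\rho)$ of these vertices. Deleting all vertices of the corresponding bicycle in $\Gamma$ lowers $\chi$ by $O(\log\rho)$.

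Repeating this, we obtain $r\ge(\rho-1)/(C\log\log N)$. Since $\eta\le\exp(-Ca(\log\log N)^2)$ for large $N$, the lemma follows.
\end{proof}

A \emph{system} $w=(w_1,\dots,w_p)$ is a sequence of walks in $G$. Let $|w|$ be its total length and $\sigma(w)$ the product of the signs along it. Let $K(w)$ be the subgraph formed by its edges, $\rho(w)$ the rank of $K(w)$, and $O(w)$ the set of edges traversed an odd number of times. The system is \emph{even} if $O(w)=\emptyset$, and \emph{closed} if all its walks are closed. Note that $\E\sigma(w)$ is $1$ for even systems and $0$ otherwise.

The endpoints of the walks are the \emph{marks}. There are $2p$ labelled marks in general; for a closed system we keep only the $p$ starting points. The \emph{nodes} of $K(w)$ are the marked vertices and the vertices of degree at least three. All other vertices have degree two, so the nodes cut $K(w)$ into paths, called \emph{chains}. Each walk is a succession of whole chains. Counting degrees shows that there are at most $3\rho(w)+6p$ chains. A chain is \emph{long} if it has at least $\Lambda$ edges.

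Every edge of $K(w)$ outside $O(w)$ is traversed at least twice. Hence
\begin{equation}\label{surplus}
\kappa(w):=|w|-2|K(w)|+|O(w)|\ge0 .
\end{equation}

\begin{lemma}\label{trav}
Fix a subgraph $K$ of rank at most $s_1$, the marks, and the set $O$. The systems of $p$ walks with these data satisfy
\[
\sum_wq^{-\kappa(w)/4}\le\prod_{\text{nodes }v}D_v^{\,2\deg v+\mu_v}.
\]
Here $\mu_v$ is the number of marks at $v$, while $D_v=C$ if all chains at $v$ are long and $D_v=Q$ otherwise.
\end{lemma}

\begin{proof}
A walk in $K$ of length $k\le h$ from a given vertex either meets no node, or is determined by the last node it meets, the time at which this happens, its course until then, and the next edge. There are at most $Q$ nodes. By Lemma \ref{basic}(b) there are therefore at most $Q$ such walks. Cut longer walks into blocks of length $h$ and use $Qq^{-h/4}\le1/2$. We find that the sum of $q^{-|u|/4}$, over all walks $u$ in $K$ from a node $v$ to a node, is at most $Q$. We include the empty walk in this sum. If all chains at $v$ are long, the sum is at most $1+dq^{-\Lambda/4}Q\le2$.

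Call \emph{essential} the first traversal of each chain in $O$ and the first two traversals of each other chain. The remaining traversals have total length $\kappa(w)$. Cut $w$ at the start of each walk and after each essential traversal. Each piece starts at a node $v$ determined by the marks and the earlier pieces. It consists of a possibly empty walk $u$ of inessential traversals, followed either by one essential traversal or by a symbol indicating the end of the walk.

Give the piece the weight $q^{-|u|/4}$. By the first paragraph, the possible pieces at $v$ have total weight at most $D_v$. After dividing by $D_v$, we may treat the weights as transition probabilities of a process that stops at the $p$-th end symbol. The normalized weights of all systems thus add up to at most one. Finally, at most $2\deg v+\mu_v$ pieces start at $v$.
\end{proof}

\section{Convergence of the moments}

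For $t>0$ and $\epsilon=\pm1$, let
\[
f_{t,\epsilon}(x)=\tfrac12\,x^m(1+\epsilon x),\qquad m=2\lfloor tM^2\rfloor .
\]
Let $H$ be a GOE matrix of size $N'=\lfloor M^3\rfloor$ with off-diagonal variance $1/N'$. The main technical statement is as follows.

\begin{prop}\label{moments}
There are events $\Omega_N$ with $\Prob(\Omega_N)\to1$, on which
\[
\|A_N\|\le2\sqrt q\,\big(1+CM^{-2}\log^{4/3}N\big),
\]
such that for all fixed $p$, $t_j$ and $\epsilon_j$ the two limits
\[
\lim\E\Big[1_{\Omega_N}\prod_{j=1}^p\Tr f_{t_j,\epsilon_j}\Big(\frac{A_N}{2\sqrt q}\Big)\Big],
\qquad
\lim\E\prod_{j=1}^p\Tr f_{t_j,\epsilon_j}\Big(\frac H2\Big)
\]
exist, are finite and are equal. Their common value is the product of the values corresponding to $\{j:\epsilon_j=1\}$ and to $\{j:\epsilon_j=-1\}$.
\end{prop}

The proof rests on one counting estimate. Call a closed system \emph{regular} if all its chains are long, its marks are $p$ distinct vertices of degree two, its other nodes have degree three, and each edge is traversed exactly twice.

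\begin{lemma}\label{count}
Let $\tau>0$, and let $\mathcal F$ be a set of even systems of $p$ walks, each system having rank at most $s_1$ and exactly $\ell$ long chains. Then
\begin{equation}\label{counteq}
\sum_{w\in\mathcal F}e^{\rho(w)}\,q^{-|w|/2}\,e^{-\tau|w|}\le R\,\Big(\frac{C\ell^{1/3}}{\tau M}\Big)^{\ell},
\end{equation}
where the last factor is $1$ if $\ell=0$. One can take $R=N^C$ in general, $R=CM^p$ if the systems are closed, and $R=N^{-\delta}M^p$ if they are closed and not regular. Moreover,
\begin{equation}\label{shorteven}
\sum_{\substack{w\text{ an even closed walk}\\ |w|\le\Lambda}}q^{-|w|/2}\le N^\gamma\exp\big(C(\log\log N)^2\big).
\end{equation}
\end{lemma}

The lemma is proved in Section \ref{seclemma}. We first deduce Theorem \ref{main} from Proposition \ref{moments}, following the last step of \cite{Sos}.

Put $\xi_i^{\pm}=M^2(\pm\lambda_i/\sqrt q-2)$ and $Z^\pm(t)=\sum_ie^{t\xi_i^\pm}$. On $\Omega_N$ all $\xi_i^\pm$ are at most $C\log^{4/3}N$. Treating separately the eigenvalues with $\max_\pm\xi_i^\pm<-\log^2N$, we obtain
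\[
\Big|\Tr f_{t,\epsilon}\Big(\frac{A_N}{2\sqrt q}\Big)-Z^\epsilon(t)\Big|\le o(1)\,\big(1+Z^+(t)+Z^-(t)\big)\quad\text{on }\Omega_N,
\]
with a deterministic $o(1)$. Summing over $\epsilon$ bounds $Z^++Z^-$ in terms of the traces. So the joint moments of the variables $1_{\Omega_N}Z^\pm(t)$ have the limits given by Proposition \ref{moments}.

The same reasoning applies to $H$, because all its moments in the proposition are bounded, which allows us to insert an event of probability tending to one. At each edge the points of $H$ converge to the Airy$_1$ process. The bounds on all moments of all $Z^\pm(t)$ give uniform integrability. The limits in the proposition are therefore the joint moments of the Laplace transforms of two independent Airy$_1$ processes.

By the continuity theorem for Laplace transforms, the moment measures of the pair $(\{\xi_i^+\},\{\xi_i^-\})$ on $\Omega_N$ converge on products of half-lines $(a,\infty)$. The number of Airy$_1$ points in such a half-line has a finite exponential moment. The method of moments, applied to the numbers of points in half-lines, now gives Theorem \ref{main}.

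\subsection{Truncation of the walks}

\begin{lemma}\label{second}
Let $\mathcal W$ be any set of systems of rank at most $s_0$, each consisting of $p$ walks of length at most $n_*$. Put $Y=\sum_{w\in\mathcal W}q^{-|w|/2}\sigma(w)$. Then $\E Y^2\le\exp(C\log^{3/2}N)$. If all systems in $\mathcal W$ have rank exactly $s_0$, then $\E Y^2\le e^{-s_0/2}$.
\end{lemma}

\begin{proof}
The second moment is the sum of $q^{-(|w|+|w'|)/2}$ over the pairs with $O(w)=O(w')$. Such a pair is an even system of $2p$ walks. For the pairs of joint rank at most $s_1$, apply (\ref{counteq}) with $\tau=(\ell+1)/n_*$:
\[
\sum e^{\rho(w,w')}q^{-(|w|+|w'|)/2}\le N^C\Big(1+\sum_{\ell\ge1}\big(C\ell^{-2/3}\log N\big)^\ell\Big)\le\exp(C\log^{3/2}N).
\]
Since $\rho(w,w')\ge\rho(w)$, both assertions follow once we show that the pairs of joint rank greater than $s_1$ contribute at most $\exp(-\delta\log^4N)$.

Write $O$ for the common odd set. By (\ref{surplus}), the weight of a pair is
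\[
q^{-|K(w)|-\kappa(w)/2}\cdot q^{-|K(w')\setminus O|-\kappa(w')/2}.
\]
Each of the two systems has at most $4s_0$ chains. We list the marks, the chains of $K(w)$, those among them that form $O$, and the chains of $K(w')$ outside $O$. The sum of $q^{-|u|}$ over all walks $u$ of length at most $n_*$ is at most $dNn_*$. Together with Lemma \ref{trav}, this bounds the total weight by $\exp(C\log^3N)$.

We gain a further factor from the large joint rank. Add the chains of $K(w')\setminus O$ to $K(w)$ one edge at a time. An edge can raise the rank only if it ends a chain or ends in the vertex set $S$ of $K(w)$. So one of these chains visits $S$ at least $\delta\log^6N$ times.

Now $|S|\le2pn_*$. By Lemma \ref{basic}(a), a uniformly random walk of length $n_*$ with any given first edge visits $S$ at most $\Lambda+2n_*|S|/N\le2\Lambda$ times on average. By Markov's inequality and the Markov property, it makes $5\Lambda i$ visits with probability at most $2^{-i}$. The sum over the chain in question thus gains a factor $\exp(-\delta\log^4N)$.
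\end{proof}

Let $B$ be the signed non-backtracking matrix: $B_{ef}=\sigma_f$ if $f$ may follow $e$ in a walk, and $B_{ef}=0$ otherwise. Put
\[
X_n=q^{-n/2}\Tr B^n,\qquad b_n=q^{-n/2}\max_{e,f}|(B^n)_{ef}|,\qquad
\Omega_N=\Big\{\max_{n\le n_*}b_n\le2\exp(\log^{5/3}N)\Big\}.
\]

\begin{lemma}\label{trunc}
We have $\Prob(\Omega_N^c)\le\exp(-\log^{5/3}N)$. Uniformly in $1\le n_1,\dots,n_p\le n_*$,
\begin{equation}\label{trunceq}
\E\big[1_{\Omega_N}X_{n_1}\cdots X_{n_p}\big]=\sum_wq^{-|w|/2}+O\big(e^{-\delta\log^{5/3}N}\big),
\end{equation}
where the sum is over the even closed systems with lengths $n_1,\dots,n_p$ and rank less than $s_0$.
\end{lemma}

\begin{proof}
The rank of a walk grows by at most one at each step. Stopping the walk when its rank reaches $s_0$, we get
\[
q^{-n/2}(B^n)_{ef}=Y_{n,e,f}+\sum_{k=1}^n\sum_gZ_{k,e,g}\;q^{-(n-k)/2}(B^{n-k})_{gf}.
\]
Here $Y_{n,e,f}$ collects the walks of rank less than $s_0$. The term $Z_{k,e,g}$ collects the walks of length $k$ that follow $e$, end with $g$, and reach rank $s_0$ at their last step.

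Apply Lemma \ref{second} and Chebyshev's inequality to these $N^{O(1)}$ sums. Outside an event of probability at most $\exp(-\log^{5/3}N)$, all of them satisfy $|Y|\le\exp(\log^{5/3}N)$ and $|Z|\le e^{-s_0/8}$. Then $b_n\le\exp(\log^{5/3}N)+\frac12\max_{k<n}b_k$, and $\Omega_N$ holds by induction.

Next expand $X_{n_1}\cdots X_{n_p}$ over closed systems. Read the walks in order, and stop when the rank of the part read so far reaches $s_0$. The product becomes $Y$ plus $N^{O(1)}$ further terms, where $Y$ collects the systems of rank less than $s_0$. Each further term is a sum $Z$ over systems of rank exactly $s_0$, multiplied by at most $p$ entries of matrices $q^{-k/2}B^k$ with $k\le n_*$. On $\Omega_N$, the expected absolute values of these terms add up to at most $\exp(C\log^{5/3}N-s_0/4)$. Also
\[
\E\big[|Y|1_{\Omega_N^c}\big]\le\exp\big(C\log^{3/2}N-\tfrac12\log^{5/3}N\big)
\]
by the Cauchy--Schwarz inequality. The sum in (\ref{trunceq}) is $\E Y$.
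\end{proof}

\subsection{The proof of Proposition \ref{moments}}

\paragraph{From traces to walks.}
The Ihara--Bass formula \cite{Bass} for $G'$, divided by the one for $G$, reads
\[
\det(I-zB)=(1-z^2)^{N(d-2)/2}\det\big((1+qz^2)I-zA_N\big).
\]
If $A_N$ has an eigenvalue of modulus $2\sqrt q\cosh\theta$ with $\theta>0$, then $B$ has one of modulus $\sqrt q\,e^\theta$. Hence $e^{\theta n_*}\le dNb_{n_*}$. On $\Omega_N$ this gives $\theta\le3M^{-1}\log^{2/3}N$, which is the asserted bound on the norm.

Let $T_n$ be the Chebyshev polynomials, and let
\[
d\nu(x)=\frac2\pi\,\frac{dq\sqrt{1-x^2}}{d^2-4qx^2}\,dx,\qquad |x|\le1,
\]
be the Kesten--McKay law \cite{McK}. For $n\ge1$, the integral $\int2T_n\,d\nu$ equals $-(d-2)q^{-n/2}$ if $n$ is even and $0$ if $n$ is odd. The determinant formula therefore gives
\[
X_n=2\Tr T_n\big(A_N/2\sqrt q\big)-N\int2T_n\,d\nu .
\]
If $S_m$ denotes the simple random walk on $\mathbb Z$, then $x^m=\E T_{|S_m|}(x)$. Consequently
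\begin{equation}\label{expand}
\Tr f_{t,\epsilon}\Big(\frac{A_N}{2\sqrt q}\Big)=N\int f_{t,\epsilon}\,d\nu+\sum_{n\ge1}a(n)X_n,\qquad
a(n)=\frac{\Prob(S_m=n)+\epsilon\,\Prob(S_{m+1}=n)}2 .
\end{equation}
Near $x=\pm1$, the density of $N\nu$ is asymptotic to $N'$ times the semicircle density $\frac2\pi\sqrt{1-x^2}$. So the first term in (\ref{expand}) and its semicircle analogue for $H$ have the same finite limit. It remains to compare the moments of the traces after subtracting these constants.

By the local limit theorem, uniformly for bounded $n/M$,
\begin{equation}\label{llt}
Ma(n)=\epsilon^ng_t(n/M)+o(1),\qquad g_t(u)=(4\pi t)^{-1/2}e^{-u^2/4t}.
\end{equation}
Moreover, for all $n\geq1$ and $\ell\ge0$,
\begin{equation}\label{coef}
M|a(n)|\le Ce^{-\delta n^2/M^2}\le C^{\ell+1}e^{-\tau_\ell n},\qquad\tau_\ell=\sqrt{\ell+1}/M .
\end{equation}
On $\Omega_N$ we have $|X_n|\le CN\exp(3nM^{-1}\log^{2/3}N)$ for all $n$. The terms $n>n_*$ in (\ref{expand}) thus add up to $O(e^{-\delta\log^2N})$, while the others add up to at most $\exp(C\log^{5/3}N)$. We may discard the terms $n>n_*$.

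\paragraph{Diagrams.}
Take $p$ oriented polygons with $n_1,\dots,n_p$ sides, each with a distinguished corner. A \emph{gluing} is a pairing of all the sides, with a choice of one of the two identifications for each pair. It produces a graph whose edges are each traversed twice by the boundaries of the polygons. The gluing is \emph{reduced} if this graph has no vertex of degree one; the boundaries are then closed walks.

In a reduced gluing, suppress the vertices of degree two that carry no distinguished corner. The result is called a \emph{diagram}. The gluing is recovered from its diagram and the lengths $u_e\ge1$ of the edges. The number $n_j=n_j(u)$ is the sum of the $u_e$ along the $j$-th boundary.

A diagram with $\ell$ edges and $V$ vertices satisfies $3V\le2\ell+p$. Equality holds exactly when the distinguished corners lie at $p$ different vertices of degree two and all other vertices have degree three. We call such diagrams \emph{regular}. We claim that for both matrices the centered moments converge to
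\begin{equation}\label{limit}
\sum_{\mathcal D}\int_{\mathbb R_+^{\ell}}\prod_{j=1}^pg_{t_j}\big(n_j(u)\big)\,du,
\end{equation}
where $\mathcal D$ runs over the regular diagrams in which no edge is shared by boundaries with different $\epsilon_j$. Such a diagram is the disjoint union of a diagram for the indices with $\epsilon_j=1$ and one for those with $\epsilon_j=-1$. So the claim also gives the factorization in the proposition.

For a fixed regular diagram with $\ell$ edges, (\ref{llt}) and (\ref{coef}) show that
\begin{equation}\label{riemann}
M^{p-\ell}\sum_{u}\prod_{j=1}^pa_j\big(n_j(u)\big)
\end{equation}
behaves as a Riemann sum for the integral in (\ref{limit}), with the additional sign $\prod_j\epsilon_j^{n_j(u)}$. If some edge $e$ is shared by boundaries of opposite signs, this sign alternates with $u_e$ and (\ref{riemann}) tends to zero. Otherwise the sign is $1$ and (\ref{riemann}) tends to the integral.

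\paragraph{The Gaussian matrix.}
By Wick's formula, $\E\prod_j\Tr H^{m_j}$ is the sum of $N'^{\,\#\text{vertices}-\#\text{edges}}$ over all gluings. Subtracting the semicircle moments removes the gluings in which some polygon folds into a tree. In the other gluings we delete the leaves repeatedly, as in \cite{Oko,LZ}. This does not change the weight.

If an $m$-gon is left with $n\ge1$ sides, the deleted sides form a non-crossing partial pairing on the circle that covers none of the remaining sides. It is determined by its $(m-n)/2$ opening sides, and these form an arbitrary subset. There are thus $2^m\Prob(S_m=n)$ possibilities. The centered moment for $H$ is therefore
\[
\sum_{\text{diagrams}}N'^{\,V-\ell}\sum_u\prod_{j=1}^pa_j\big(n_j(u)\big),
\]
where only $\ell=O(M^2)$ occurs.

There are at most $C^\ell\ell^\ell/V!$ diagrams with given $\ell$ and $V$. Indeed, once its vertices are labelled, a diagram is determined by the degrees, the matching of the half-edges, the twisting of the edges and the distinguished corners. By (\ref{coef}), the sum over $u$ is at most $C^\ell M^{-p}(M/\sqrt\ell)^\ell$ in absolute value. Since $N'^{\,V}/V!\le e^\ell(N'/\ell)^V$, these diagrams contribute at most
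\[
\big(C\ell^{-1/6}\big)^\ell\,(\ell/N')^{(2\ell+p)/3-V}.
\]
By dominated convergence only the regular diagrams survive. For them $N'^{\,V-\ell}=(1+o(1))M^{p-\ell}$, and we obtain (\ref{limit}).

\paragraph{The signed graph.}
Insert (\ref{trunceq}) into the product of the sums in (\ref{expand}). Then apply (\ref{coef}) and Lemma \ref{count} with $\tau=\tau_\ell$. The systems that are not regular contribute $O(N^{-\delta})$. The regular ones with $\ell$ chains contribute at most $(C\ell^{-1/6})^\ell$. So it suffices to treat each fixed $\ell$.

In a regular system, the three passages through a vertex of degree three use the three different pairs of edges, because there is no backtracking. Hence a regular system is the same thing as a regular diagram, a choice of lengths $u_e\ge\Lambda$, and an embedding in $G$ of the resulting subdivided graph $\Gamma$.

We first count the immersions of $\Gamma$, that is, the homomorphisms that are injective on the directed edges leaving each vertex. Let $V_3$ be the number of vertices of degree three, so that $\ell=p+3V_3/2$. Choose the images of the nodes and of the edges at the nodes, and apply Lemma \ref{basic}(a) to each chain. The number of immersions, multiplied by $q^{-|\Gamma|}$, is
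\[
(1+o(1))\,\big(Ndq(q-1)\big)^{V_3}(Ndq)^p(Ndq)^{-\ell}
=(1+o(1))\Big(\frac{Ndq}{(q-1)^2}\Big)^{-V_3/2}=(1+o(1))\,M^{p-\ell}.
\]
The lengths with $\min_eu_e<10\Lambda$ contribute $O(\Lambda/M)$, both here and in (\ref{riemann}). For the other lengths we check that a uniformly random immersion is injective with probability $1-o(1)$.

Remove from the interior of each chain a segment of $\Lambda$ edges, leaving a forest. By Lemma \ref{basic}(a), the restriction of the immersion to the forest has density $1+o(1)$ with respect to the uniform law on immersions of the forest. Under that law the components are independent, and each path is a uniformly random walk. The segments can be chosen to avoid any two given vertices, or any given path of length at most $\Lambda$.

It follows that two vertices at distance greater than $\Lambda$ have the same image with probability $O(1/N)$. If two closer vertices have the same image, then some path of length at most $\Lambda$ is mapped to a closed walk. By (G2), this has probability $O(N^{\gamma-1})$ for each of the $O(n_*\Lambda)$ such paths. The total probability is $O(n_*^2/N+n_*\Lambda N^{\gamma-1})=o(1)$.

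Each regular diagram therefore contributes (\ref{riemann}) up to $o(1)$, and we again obtain (\ref{limit}). \qed

\subsection{The proof of Lemma \ref{count}}\label{seclemma}

Delete from $K(w)$ the edges and inner vertices of the long chains. We call the remaining components \emph{clusters}. A cluster is regarded as a subgraph of $G$, together with its labelled marks and its \emph{legs}, the directed edges by which long chains leave it. The marked graph $K(w)$ is specified by its set of clusters, a matching of the $2\ell$ legs, and one walk for each matched pair.

For an even system, $q^{-|w|/2}=q^{-|K(w)|}q^{-\kappa(w)/2}$, and $\rho(w)$ is at most the number of chains. By Lemma \ref{trav}, the part of (\ref{counteq}) with a given marked graph is therefore bounded by a product over long chains and clusters. A long chain of length $u$ has weight $Cq^{-u}e^{-\tau u}$. A cluster $\Gamma$ with $k$ chains, $j$ legs and $\mu$ marks has weight
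\[
\omega(\Gamma)=q^{-|\Gamma|}Q^{k+j+\mu},
\]
and $Q$ may be replaced by $C$ when $k=0$.

By Lemma \ref{basic}(a), the long chains joining two given legs have total weight at most $C/(N\tau)$. There are at most $(2\ell)^\ell$ matchings. Put
\[
y=\big((\ell+1)/N\big)^{1/3}\le QN^{-1/3}.
\]
For a set $S$ of marks, let $z(S)$ be the sum of $\omega(\Gamma)y^j$ over the possible clusters whose set of marks is $S$. The unmarked clusters form an unordered set. The left side of (\ref{counteq}) is thus at most
\begin{equation}\label{gas}
\Big(\frac{C\ell}{N\tau}\Big)^\ell y^{-2\ell}\;e^{z(\emptyset)}\sum_\pi\prod_{S\in\pi}z(S)
\le\Big(\frac{C\ell^{1/3}}{\tau M}\Big)^\ell e^{z(\emptyset)}\sum_\pi\prod_{S\in\pi}z(S),
\end{equation}
where $\pi$ runs over the partitions of the set of marks.

We now estimate $z(S)$. Unmarked nodes have degree at least three, so a cluster of rank $\rho$ satisfies
\[
k\le3\rho+j+3\mu .
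\]
It has at most $Q$ nodes, and its chains are shorter than $\Lambda$. Hence its underlying graph, the lengths of its chains and the positions of its marks and legs can be chosen in at most $Q^{k+j+\mu+1}$ ways. Apply Lemma \ref{embed} with $a$ large, and sum over $k$ and $\rho$. For a given set of marks and a given number $j$ of legs, we obtain
\begin{align}
\sum_{\rho(\Gamma)=0}\omega(\Gamma)y^j&\le NQ\,(Qy)^j,\label{tree}\\
\sum_{\rho(\Gamma)\ge1}\omega(\Gamma)y^j&\le N^\gamma\exp\big(C(\log\log N)^2\big)(Qy)^j.\label{cyc}
\end{align}
Each leg costs $Qy=N^{-1/3+o(1)}$.

\emph{Unmarked clusters.} Every component of $K(w)$ contains a mark, so $j\ge1$. By (\ref{cyc}), the clusters of positive rank contribute at most $N^{\gamma-1/3+o(1)}$. In a tree cluster, the sum of $\deg v-2$ over the nodes equals $j-2$. Hence $j\ge3$, with equality only for a single node of degree three. These single nodes contribute at most $CNy^3=C(\ell+1)$. By (\ref{tree}), all other trees contribute at most $N^{-1/3+o(1)}$. Thus
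\[
z(\emptyset)\le C(\ell+1)+N^{-\delta},
\]
where the second term accounts for everything but single nodes of degree three.

\emph{Marked clusters.} In general (\ref{tree}) and (\ref{cyc}) give $z(S)\le N^2$. Together with (\ref{gas}), this proves (\ref{counteq}) with $R=N^C$.

If the system is closed, all degrees are at least two, so a tree cluster has $j\ge2$. When $j=2$, all its nodes have degree two and are therefore marked. A single node of degree two with one mark contributes at most $CNy^2\le CM(\ell+1)^{2/3}$. The other trees with $j=2$ have $|S|\ge2$ and contribute at most $N^{1/3+o(1)}$. The trees with $j\ge3$ contribute at most $N^{o(1)}$, and the clusters of positive rank at most $N^{\gamma+o(1)}$. Since $\gamma<1/3$,
\[
z(S)\le CM(\ell+1)^{2/3}\,1_{|S|=1}+N^{-\delta}M^{|S|},
\]
where the second term accounts for everything but single nodes of degree two with one mark. This proves (\ref{counteq}) with $R=CM^p$.

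Now let the system be closed and not regular. If some cluster is not one of the two kinds of single node just singled out, we gain a factor $N^{-\delta}$ in (\ref{gas}). Otherwise all chains are long and one of them is traversed more than twice. Then $\kappa(w)\ge\Lambda$, and the factor $q^{-\kappa(w)/4}$ not used in Lemma \ref{trav} gives the gain.

Finally, an even closed walk of length at most $\Lambda$ has no long chain. Its graph is one cluster of positive rank without legs, so (\ref{shorteven}) follows from (\ref{cyc}). This proves the lemma and completes the proof of Theorem \ref{main}. \qed

\section{Towers of Ramanujan graphs}

To iterate (\ref{ram}), we measure (G2) and (G3) by two quantities whose change under a random lift is easy to control. For a simple $d$-regular graph $G$ on $N$ vertices, put
\[
\Phi(G)=\sum_{k\le\Lambda(N)}q^{-k}\cN_k(G),\qquad
\Psi(G)=\sum_{\text{bicycles }\Gamma\subset G}\beta^{-|\Gamma|^2},
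\]
where $\beta=\beta(d)$ is a large constant. Call $G$ \emph{good} if it is Ramanujan, $\Phi(G)\le N^{1/4}$ and $\Psi(G)\le N^{-1/3}$.

Large good graphs satisfy (G1)--(G3) with fixed constants and $\gamma=1/4$. Indeed, (G2) for $k>\Lambda$ follows from Lemma \ref{basic}(a), and every bicycle has at least $\delta\sqrt{\log N}$ edges. Theorem \ref{main} applies to every sequence of good graphs, and $F_1(0)^2>2/3$. Hence at least $2/3$ of the signings of any sufficiently large good graph are admissible.

\begin{lemma}\label{step}
Let $G$ be a sufficiently large good graph, and let $G'$ be its $2$-lift under a uniformly random signing. Then $\E\Psi(G')\le0.51\,\Psi(G)$, and
\[
\Prob\big(G'\text{ is Ramanujan and }\Phi(G')>(2N)^{1/4}\big)\le N^{-1/5}.
\]
\end{lemma}

\begin{proof}
A bicycle of $G$ has two injective lifts with probability $1/4$, and none otherwise. So the bicycles of $G'$ that project injectively contribute $\Psi(G)/2$ to the expectation.

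Let $\Gamma'$ be any other bicycle of $G'$. The projection is injective on fundamental groups, so the image of $\Gamma'$ contains a bicycle $\Gamma$. We have $|\Gamma|<|\Gamma'|$. Otherwise $\Gamma$ would be the whole image and would have as many edges and vertices as $\Gamma'$, making the projection injective.

For given $\Gamma$, the graph $\Gamma'$ contains one of the two preimages of a fixed vertex of $\Gamma$. There are at most $C^m$ connected subgraphs with $m$ edges through a given vertex. For large $\beta$,
\[
\sum_{m>|\Gamma|}2C^m\beta^{-m^2}\le0.01\,\beta^{-|\Gamma|^2}.
\]
This proves the first assertion.

A closed walk $w$ of $G$ has $1+\sigma(w)$ closed lifts. If $G'$ is Ramanujan, each term of $\Phi(G')$ with $k>\Lambda(N)$ is at most $2$, by Lemma \ref{basic}(a). In that case
\[
\Phi(G')\le\Phi(G)+U+2\Lambda(2N),\qquad U=\sum_{\substack{w\text{ closed}\\|w|\le\Lambda(N)}}q^{-|w|}\sigma(w).
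\]
The mean of $U$ is a sum over even closed walks. Those that wind around a single cycle of length $k\ge3$ contribute at most $2kq^{-2k}/(1-q^{-2k})$. This is at most $8/63$ times the contribution $2kq^{-k}$ of that cycle to $\Phi(G)$. The other even closed walks cover a bicycle, so $|w|>2L$. By (\ref{shorteven}), they contribute at most
\[
q^{-L}N^{1/4}\exp\big(C(\log\log N)^2\big)=o(N^{1/4}).
\]
Thus $\E U\le0.13\,N^{1/4}$.

The signs of edge-disjoint walks are independent. The closed walks of length at most $\Lambda$ through a given edge have total weight at most $2\Lambda^2$. Hence $\operatorname{Var}U\le2\Lambda^3\Phi(G)$. Since $2^{1/4}>1.18$, Chebyshev's inequality gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
We first check that $G^{(0)}$ is good with probability tending to one. In the configuration model, follow a walk of length $k\le\Lambda$ and reveal the edges as they are needed. Each new edge returns to an earlier vertex with probability $O(k/N_0)$. A closed walk either makes two such returns, which has probability $O(k^4/N_0^2)$, or winds around one cycle through its starting point, which has probability $O(k/N_0)$. Hence $\E\cN_k\le Ckq^k$ and $\E\Phi\le C\Lambda^2$.

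In the same way, the expected number of bicycles with $m\le\log N_0$ edges is at most $C^m/N_0$. For larger $m$ this bound holds deterministically, after increasing $C$. Thus $\E\Psi\le C/N_0$. The graph is simple with probability bounded from below. Given this, it is Ramanujan with probability bounded from below, by \cite{HMY}. So both expectation bounds hold for $G^{(0)}$, with larger constants.

Let $N_i=2^iN_0$, and let $T$ be the first index for which $G^{(i)}$ is not good. For $i<T$, the graph $G^{(i+1)}$ exists and is simple and Ramanujan. It is a uniformly random lift conditioned on an event of probability at least $2/3$. Since
\[
2^{1/3}\cdot\tfrac32\cdot0.51<1,
\]
Lemma \ref{step} shows that $N_i^{1/3}\Psi(G^{(i)})$, stopped at $T$, is a nonnegative supermartingale. The probability that it ever exceeds $1$ is $O(N_0^{-2/3})$. The probability that the bound on $\Phi$ fails at some step up to $T$ is at most $o(1)+\frac32\sum_iN_i^{-1/5}=o(1)$. Therefore $\Prob(T=\infty)\to1$.
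\end{proof}

\subsection{Examples}\label{secex}

The expectation bounds just proved, together with Friedman's theorem \cite{Fri} and Lemma \ref{basic}(a), show that a uniformly random simple $d$-regular graph satisfies (G1)--(G3) with probability tending to one.

For an explicit example, let $q$ and $r$ be distinct primes congruent to $1$ modulo $4$, with $q$ a square modulo $r$, and let $r\to\infty$. Lubotzky, Phillips and Sarnak \cite{LPS} constructed a $(q+1)$-regular non-bipartite Ramanujan Cayley graph of $\mathrm{PSL}_2(\mathbb F_r)$ with girth $g\ge2\log_qr$. Its generators are the images of a free basis of a free group and of the inverses of that basis. Let $G$ be the Schreier graph of these generators on the projective line, so that $N=r+1$. It is a quotient of the Cayley graph, so it is Ramanujan and (G1) holds.

A closed walk in $G$ is a cyclically reduced word together with one of its fixed points. A nontrivial group element has at most two fixed points. A uniformly random reduced word of length $k\ge1$ represents the identity with probability at most $q^{-\lfloor(g-1)/2\rfloor}\le q/r$. This is trivial for $k<g$, and for $k\ge g$ it follows by conditioning on all but the last $\lfloor(g-1)/2\rfloor$ letters. Hence $\cN_k(G)\le Cq^k$, which gives (G2).

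A bicycle with $m$ edges gives two words $a,b$ of length at most $2m$ that generate a free group of rank two and fix the same point. Point stabilizers are metabelian. So the nontrivial word $[[a,b],[a,b^{-1}]]$ represents the identity, and $32m\ge g$. This gives (G3).

By Theorem \ref{main}, the proportion of signings of these graphs that give a Ramanujan $2$-lift tends to $F_1(0)^2$.

\end{document}
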